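\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{conv}{Convention}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\mf}{\mathfrak}
\newcommand{\bs}{\backslash}
\let\epsilon\varepsilon
\let\phi\varphi
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}

\title[Counting Solutions of Automorphic Equations]{Counting Solutions of Algebraic Equations in Automorphic Functions}
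\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q\colon\Omega\to S$ be the uniformization of a connected Shimura variety of dimension $N$, with $\Omega\subset\C^N$. Let $V\subset\C^N\times S$ be a free variety of dimension $N$ whose projection to $\C^N$ has dimension $d$. We prove that the points $(x,q(x))$ of $V$ with $x\in r\Omega$, weighted by $(1-r)^d$, have a limit distribution on a Zariski open subset of $V$ as $r\to1$. We give a geometric condition which is necessary and sufficient for the limit to be non-zero. Under this condition the points are Zariski dense in $V$, also when $\dim V>N$. Eterovi\'c and Zhao had proved Zariski density for $d=N$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a connected Shimura variety $S=\Gamma\bs\Omega$ of dimension $N\ge1$, with uniformization $q\colon\Omega\to S$, and let $E_q$ be the graph of $q$. Through the Harish-Chandra embedding, $\Omega$ is the open unit ball of a norm $\|\cdot\|$ on $\C^N$. The adjoint group is a product $\mathbf G=\mathbf G_1\times\dots\times\mathbf G_n$ of $\Q$-simple groups, and $\Omega$, $\C^N$ and (up to a finite cover) $S$ split accordingly. For $I\subset\{1,\dots,n\}$, a subscript $I$ denotes projection to the factors indexed by $I$, and $N_I=\dim S_I$.

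Let $V\subset\C^N\times S$ be an irreducible variety and $\pi\colon V\to\C^N$ the projection. Throughout, $A$ is the Zariski closure of $\pi(V)$, $d=\dim A$, $V_p\subset S$ is the fiber over $p\in A$, and $W$ is an irreducible component of a very general fiber. Following \cite{EZ}, $V$ is \emph{broad} if $\dim V_I\ge N_I$ for all $I$. It is \emph{free} if $q(A\cap\Omega)$ is Zariski dense in $S$ and the projection of $V$ to $S$ lies in no proper weakly special subvariety.

The existential closedness problem asks for geometric conditions under which $V\cap E_q$ is Zariski dense in $V$. Eterovi\'c and Zhao \cite[Theorem 1.1]{EZ} showed that $d=N$ is such a condition. Our first result allows any value of $d$, and also gives the number of solutions.

\begin{thm}\label{thm:algebraic}
Let $V$ be irreducible and free, and suppose that
\begin{equation}\label{eq:cond}
d-\dim A_{I^c}+\dim W_I\ge N_I\qquad\text{for all }I\subset\{1,\dots,n\}.
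\end{equation}
Then $V\cap E_q$ is Zariski dense in $V$. If $\dim V=N$ and $Q\subset S$ is a sufficiently large compact set, then the number of isolated points of $V\cap E_q$ in $r\Omega\times Q$ lies between two positive multiples of $(1-r)^{-d}$ as $r\to1$.
\end{thm}

Condition \eqref{eq:cond} says that the inequality $\dim V_I\ge N_I$ survives when the coordinates $x_{I^c}$ are given general constant values. It holds whenever $d=N$. If $\mathbf G$ is $\Q$-simple, it just says that $V$ is broad.

\subsection{Broadness at infinity}
Theorem \ref{thm:algebraic} follows from an exact criterion. Let $\omega_i$ be the Bergman K\"ahler form of the $i$-th factor of $\Omega$. For a tuple $k=(k_1,\dots,k_n)$ of non-negative integers, put $\omega^k=\omega_1^{k_1}\wedge\dots\wedge\omega_n^{k_n}$ and $k_I=\sum_{i\in I}k_i$.

\begin{defn}
A tuple $k$ with sum $d$ is \emph{essential} for $A$ if
\[\limsup_{r\to1}\,(1-r)^d\int_{A\cap r\Omega}\omega^k>0.\]
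The variety $V$ is \emph{broad at infinity} if some essential $k$ satisfies $k_I+\dim W_I\ge N_I$ for all $I$.
\end{defn}

We will see that essential tuples exist as soon as $A$ meets $\Omega$. The following is our main result.

\begin{thm}\label{thm:main}
Let $V$ be irreducible and free.
\begin{enumerate}[(a)]
\item If $V$ is broad at infinity, then $V\cap E_q$ is Zariski dense in $V$.
\item If $\dim V=N$, there are a smooth dense Zariski open set $V^\circ\subset V$ and a Radon measure $\mu_V$ on $V^\circ$ such that, for all $f\in C_c(V^\circ)$,
\[\lim_{r\to1}\,(1-r)^d\sum_{\|x\|<r}\mult(x,s)f(x,s)=\int f\,d\mu_V.\]
The sum is over the isolated points $(x,s)$ of $V^\circ\cap E_q$, and $\mult$ is the intersection multiplicity.
\item In (b), the support of $\mu_V$ is Zariski dense if $V$ is broad at infinity, and $\mu_V=0$ if it is not.
\end{enumerate}
\end{thm}

When $A=A_1\times\dots\times A_n$, the only essential tuple is $(\dim A_i)_i$. In that case \eqref{eq:cond} is necessary as well as sufficient for $\mu_V\neq0$. For totally geodesic $A$ we get the next statement, whose case $V=A\times W$ was predicted in \cite[\S1.1]{EZ}.

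\begin{cor}\label{cor:geodesic}
If $V$ is irreducible and free, $A\cap\Omega$ is totally geodesic, and $A\times W$ is broad, then $V\cap E_q$ is Zariski dense in $V$.
\end{cor}

In the setting of \cite[Theorem 1.1]{EZ} the limit is explicit, and freeness is not needed.

\begin{thm}\label{thm:dominant}
Suppose that $\Gamma$ acts freely and that $\dim V=d=N$. For $f\in C_c(V)$, summing over the isolated points of $V\cap E_q$,
\[\lim_{r\to1}\frac{\vol(S)}{\vol(r\Omega)}\sum_{\|x\|<r}f(x,s)=\int_{\sigma(\Omega)}\sum_{s\in V_p}f(p,s)\,dp.\]
Here $dp$ is the probability measure on the Shilov boundary $\sigma(\Omega)$ invariant under the stabilizer of $0$. In particular, if $S$ is compact, the number of these points with $\|x\|<r$ is asymptotic to $\deg(\pi)\vol(r\Omega)/\vol(S)$.
\end{thm}

Two questions are left open. We do not count the solutions that escape to the cusps or, in Theorem \ref{thm:main}, to $V\smallsetminus V^\circ$. We also do not decide which varieties with $\mu_V=0$ still have a Zariski dense set of solutions.

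\subsection{Background on existential closedness}
For the $j$-function, dominant projections were treated by Eterovi\'c and Herrero \cite{EH}, and products of a M\"obius variety with an arbitrary one by Gallinaro \cite{Gal}. Eterovi\'c and Zhao studied both cases for Shimura varieties, and conjectured that every broad and free $V$ has Zariski dense intersection with $E_q$. Aslanyan \cite{Asl} recently proved this for $j$ extended to both half-planes, by combining rescaling at the boundary with Ratner's theorems, Ax--Schanuel and Rouch\'e's theorem. On the upper half-plane he obtained partial results, and showed that the conjecture fails for powers of the modular curve. A hypothesis beyond broadness is therefore unavoidable. Example \ref{ex:counter} gives a failure of a different kind, with $A$ totally geodesic. Theorem \ref{thm:algebraic} contains a quantitative form of the conjecture for $\Q$-simple groups.

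Our proof uses the same four tools. Rescaling subvarieties at $\partial\Omega$ is a method of Mok; see \cite{CM}. Our use of expanding curves follows Shah \cite{Sh09}, and Ratner's theory was applied to totally geodesic subvarieties in \cite{UY,EZ}. For $V=\C^N\times\{s\}$, Theorem \ref{thm:dominant} is a lattice point count of the kind found in \cite{GO}. There are two further ingredients. Proposition \ref{prop:volume} locates the volume of $A\cap r\Omega$. Proposition \ref{prop:conservation} produces intersections even when $q(A\cap\Omega)$ is not dense in $S$.

\subsection{Structure of the article}
Section \ref{sec:prelim} fixes notation and collects consequences of Ax--Schanuel. In \S\ref{sec:boundary} we describe $A$ near $\partial\Omega$ and its distribution modulo $\Gamma$. Section \ref{sec:geodesic} treats totally geodesic subvarieties, and \S\ref{sec:proofs} proves the results stated above.

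\section{Shimura Varieties and Hermitian Symmetric Domains}\label{sec:prelim}

\subsection{Groups and subvarieties}
Put $G=\mathbf G(\R)^+$ and $o=0\in\Omega$, and let $\widehat\Omega\supset\C^N$ be the compact dual. A \emph{homogeneous variety} will mean an orbit in $\widehat\Omega$ of a connected algebraic subgroup of $\mathbf G(\C)$.

\begin{conv}
We take $\Gamma=\Gamma_1\times\dots\times\Gamma_n\subset G$ with each $\Gamma_i$ neat. Every $S$ has a finite cover of this form. Our hypotheses pass to the components of the preimage of $V$, and the conclusions descend once the branch locus is removed from $V^\circ$.
\end{conv}

Let $\mf g=\mf k\oplus\mf p$ be the Cartan decomposition at $o$. Let $\xi$ be the central element of $\mf k$ that induces the complex structure of $\mf p$. Call a connected semisimple subgroup $L\subset G$ without compact factors \emph{Hermitian} if $\ad\xi$ preserves its Lie algebra. Then $\Omega_L=Lo$ is a linear section of $\Omega$, and $\Omega_L=\Omega\cap L(\C)o$. The totally geodesic subvarieties of $\Omega$ are the translates $g\Omega_L$. The non-compact part $L^\perp$ of the centralizer of $L$ is again Hermitian, and $\Omega_{LL^\perp}=\Omega_L\times\Omega_{L^\perp}$.

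Call $H\subset G$ \emph{rational} if $H=\mathbf H(\R)^+$ for a connected $\Q$-subgroup $\mathbf H$ without non-trivial $\Q$-characters. Then $\Gamma\bs\Gamma H$ is closed in $\Gamma\bs G$ and has finite invariant measure. If $L$ is Hermitian, the closure of $\Gamma gL$ is $\Gamma Hg$ for a rational $H\supset gLg^{-1}$ \cite{RatB,Sh91}.

A point or subvariety is \emph{Hodge generic} if it lies in none of the countably many proper special subvarieties. A Hodge generic weakly special subvariety is a fiber of a projection $S\to S_J$. A weakly special subvariety of $\Omega$ is totally geodesic, so it is the intersection of $\Omega$ with its Zariski closure. Hence, if $V$ is free, $A$ lies in the Zariski closure of no proper weakly special subvariety of $\Omega$.

\subsection{Metrics}
Balls and volumes in $\Omega$ refer to $\omega=\sum\omega_i$. By homogeneity this metric is comparable to the Kobayashi metric, in which the distance from $o$ to $x$ is $\operatorname{artanh}\|x\|$. So $1-\|x\|$ varies by a bounded factor on any unit ball.

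By Hermann's convexity theorem \cite{Wol}, $\|x\|$ is the operator norm of a matrix $P(x)$ depending linearly on $x$. Thus $\Omega$ is a linear section of a matrix ball. Up to a factor $2$, the Kobayashi metric of a convex domain is the reciprocal of the distance to the boundary along complex lines. It follows that
\begin{equation}\label{eq:metric}
\omega\lesssim-dd^c\log\det(1-P^*P)\quad\text{on }\Omega.
\end{equation}

\begin{lem}\label{lem:finite}
Let $\dim V=N$ and let $Q\subset S$ be compact. The number of isolated points of $gV\cap E_q$ in $\mathcal B\times Q$ is bounded independently of $g\in G$ and of the unit ball $\mathcal B\subset\Omega$. So are their multiplicities at smooth points of $gV$.
\end{lem}
\begin{proof}
Translating by $\Gamma$, we may assume that $\mathcal B$ lies in a fixed compact set. There the sets $gV$, and the small translates of $E_q$ in local coordinates, form families definable in $\R_{\rm an}$. A multiplicity is the number of points into which an intersection splits under a generic small translation. Both claims follow from uniform finiteness.
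\end{proof}

\subsection{Consequences of Ax--Schanuel}
For $T\subset S$, let $\langle T\rangle$ be the smallest weakly special subvariety containing $T$.

\begin{thm}[\cite{MPT}]\label{thm:AS}
If $U$ is an irreducible analytic subset of an open set of $\Omega$, the Zariski closure of the graph of $q|_U$ has dimension at least $\dim\langle q(U)\rangle+\dim U$.
\end{thm}

The \emph{defect} of an irreducible variety $T$ is $\dim\langle T\rangle-\dim T$. A subvariety $T\subset W$ is \emph{weakly optimal} if all larger irreducible subvarieties of $W$ have larger defect. By \cite[Proposition 6.3]{DR}, finitely many proper special subvarieties contain all the weakly optimal $T\subset W$ for which $\langle T\rangle$ is not a fiber of a projection $S\to S_J$. The next lemma adapts an argument from \cite[\S5.2]{EZ}.

\begin{lem}\label{lem:typical}
A Hodge generic irreducible variety $W\subset S$ has a smooth dense Zariski open subset $W^\circ$ with the following property. For every homogeneous variety $O$ and every component $U$ of $O\cap q^{-1}(W^\circ)$, there is $J$ such that $U_J$ is a point and
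\begin{equation}\label{eq:typical}
\dim U\le(\dim O+\dim W-N)-(\dim O_J+\dim W_J-N_J).
\end{equation}
\end{lem}
\begin{proof}
Remove from $W$ its singular locus, the finitely many special subvarieties above, and the loci where a projection $W\to W_J$ has excess fiber dimension. Let $T$ be the Zariski closure of $q(U)$. Choose a weakly optimal $T'\supset T$ of no larger defect. Then $\langle T'\rangle$ is a fiber of some $S\to S_J$. So $U_J$ is a point, and the defect of $T$ is at least $N-N_J-(\dim W-\dim W_J)$. The Zariski closure of $U$ has dimension at most $\dim O-\dim O_J$. Now apply Theorem \ref{thm:AS}.
\end{proof}

An intersection of two complex submanifolds that has the expected dimension at a point persists under small perturbations: slice down to an isolated point and use Rouch\'e's theorem.

\begin{lem}\label{lem:broad}
Let $W$ be as above, $W'\subset W^\circ$ dense and Zariski open, and $O$ a homogeneous variety meeting $\Omega$. The following are equivalent.
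\begin{enumerate}[(i)]
\item $O\times W$ is broad.
\item For some $g\in G$, the set $gO\cap q^{-1}(W')$ has the expected dimension $\dim O+\dim W-N$ at one of its points.
\item For some $g\in G$, this intersection is transverse at one of its points.
\item Some $k$ with sum $\dim O$ satisfies $\omega^k|_{O\cap\Omega}\not\equiv0$ and $k_I+\dim W_I\ge N_I$ for all $I$.
\end{enumerate}
If they hold, every component of every $gO\cap q^{-1}(W^\circ)$ has the expected dimension.
\end{lem}
\begin{proof}
By \eqref{eq:typical}, (i) implies the last assertion, and hence (ii), since $G$ is transitive on $\Omega$. Persistence and Sard's theorem then give (iii). Given (iii), choose a complement to the tangent space of $gO$ inside that of $q^{-1}(W')$. Write bases of these two complementary spaces in coordinates adapted to the factors. A non-zero term in the Laplace expansion of the resulting determinant assigns $k_i$ coordinates of the $i$-th factor to $gO$ and the others to $W$. This gives (iv). Finally, (iv) forces $k_I\le\dim O_I$, which gives (i).
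\end{proof}

\begin{lem}\label{lem:complex}
Let $H$ be rational and $x\in\Omega$ Hodge generic. If $Hx$ is a complex submanifold, then $Hx=\Omega_I\times\{x_{I^c}\}$ for some $I$. If $Hx=\Omega$, then $H=G$.
\end{lem}
\begin{proof}
The set $q(Hx)$ is a closed analytic subset of $S$ of finite volume. As $S$ is hyperbolically embedded in its Baily--Borel compactification \cite{Bor}, its Fubini--Study volume is also finite. So it is algebraic, by the theorems of Bishop \cite{Bis} and Chow. The algebraic variety $\mathbf H(\C)x$ has the same dimension as $Hx$. Theorem \ref{thm:AS} then shows that $q(Hx)$ is weakly special, which proves the first claim. If $Hx=\Omega$, then $\Gamma\cap H$ has finite index in $\Gamma$, and is Zariski dense in $\mathbf G$ by Borel's density theorem.
\end{proof}

\section{Boundaries of Algebraic Subvarieties}\label{sec:boundary}
In this section $A\subset\C^N$ is any irreducible variety of dimension $d\ge1$ that meets $\Omega$. Subsection \ref{ss:cones} does not involve $\Gamma$, so it also applies to Hermitian subgroups.

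\subsection{Rescaling at the boundary}\label{ss:cones}
We use the Siegel domain realizations of \cite{WK} and \cite[Chapter III]{AMRT}. Each of the finitely many $G$-orbits in $\partial\Omega$ contains a point $e$ with the following data. There is an $\mf{sl}_2$-triple $(Y_+,Y,Y_-)$ spanning the Lie algebra $\mf s$ of a Hermitian subgroup, and $\ad Y$ gives a grading $\mf g=\mf g_{-2}\oplus\dots\oplus\mf g_2$. The space $\mf g_{-1}$ has a complex structure. A $\mathbf G(\C)$-translate of $\C^N$ containing $\Omega$ has linear coordinates $(z,u,y)$, with $z\in\mf g_{-2}\otimes\C$ and $u\in\mf g_{-1}$, such that:
\begin{enumerate}[(S1)]
\item $e=(0,0,0)$, $o=(iY_-,0,0)$, and $\Omega=\{y\in\mathcal F,\ \Imm z-\Lambda_y(u)\in C\}$. Here $\mathcal F$ is a bounded domain and $C\subset\mf g_{-2}$ an open convex cone. The real quadratic map $\Lambda_y$ is analytic in $y$, and $\Lambda_0$ is Hermitian. Near $e$, the orbit $Ge$ is $\{\Imm z=\Lambda_y(u)\}$. The subgroup of $G$ fixing $Y$ and $e$ is transitive on $C$.
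\item $a_\epsilon=\exp(-\frac12\log(\epsilon)Y)$ acts by $(\epsilon z,\sqrt\epsilon u,y)$, and $\|a_\epsilon o\|=\frac{1-\epsilon}{1+\epsilon}$ for $\epsilon\le1$. The group $\exp(\mf g_{-2}\otimes\C)$ translates $z$. For $u\in\mf g_{-1}$, the element $\exp u$ sends $(z,0,0)$ to $(z+i\Lambda_0(u),u,0)$.
\item $\xi$ is the sum of an element of $\mf s$ and an element that centralizes $\mf s$ and $\mf g_{-2}$ and acts on $\mf g_{-1}$ as $i/2$.
\end{enumerate}

Partition $A\cap\partial\Omega$ into finitely many connected semi-algebraic analytic manifolds $\Sigma$. We arrange that each lies in one $G$-orbit, that the eigenvalue $1$ of $P^*P$ has constant multiplicity on it, and that it either lies in a proper subvariety of $A$ or is \emph{generic}. The latter means that $A$ is smooth along $\Sigma$ and $T\Sigma+iT\Sigma=TA$. A proper analytic subset of $A$ meets a generic stratum in a null set.

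Let $\Sigma$ be generic, of real codimension $c$ in $A$. A \emph{chart} is a small coordinate neighborhood in $A$ of a point of $\Sigma$, with the following real analytic data:
\begin{itemize}
\item a submersion $v$ to $\R^c$ whose zero set is $\Sigma$;
\item a map $\phi\colon\Sigma\to G$ with $\phi(p)e=p$;
\item for $p\in\Sigma$, a complex affine parametrization $x_p(a,b)$ of the neighborhood, $(a,b)\in\C^c\times\C^{d-c}$, with $x_p(0)=p$ and $T_p\Sigma=\{\Imm a=0\}$.
\end{itemize}
Put
\[x_{p,\epsilon}(a,b)=x_p(\epsilon a,\sqrt\epsilon b),\qquad\Phi_{p,\epsilon}=a_\epsilon^{-1}\phi(p)^{-1}x_{p,\epsilon}.\]
Limits as $\epsilon\to0$ will be locally uniform in $(p,a,b)$. If an analytic function $F$ vanishes on $\Sigma$, then $\epsilon^{-1}F\circ x_{p,\epsilon}$ converges. This applies to $v$. It also applies to $\Pi-1$, where $\Pi$ is an analytic Hermitian matrix whose eigenvalues are those of $P^*P$ close to $1$. In particular, $\epsilon^{-1}(1-\|x_{p,\epsilon}\|)$ converges to a continuous function $\lambda_p$.

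\begin{lem}\label{lem:cone}
The maps $\Phi_{p,\epsilon}$ converge to $\Phi_p(a,b)=(\ell a+\kappa(b),\ell'b,0)$, with $\ell$ and $\ell'$ linear, $\ell$ defined over $\R$, and $\kappa$ quadratic. Write $\im\ell=\ell(\R^c)$. The image of $\Phi_p$ is the linear space
\[B_p=(\im\ell\otimes\C)\times\im\ell'\times\{0\},\]
and $\Lambda_0(\im\ell')\subset\im\ell$. Moreover $\lambda_p(w)>0$ if and only if $\Phi_p(w)\in\Omega$.
\end{lem}
\begin{proof}
The differential of the $z$-coordinate of $\phi(p)^{-1}x_p$ is real on $T_p\Sigma$, so it has the form $\ell a$. Taylor's formula now gives the limit. Write $\Sigma$ as $\Imm a=\varrho(b)+\cdots$, where $\varrho$ is a real quadratic map and the omitted terms disappear on rescaling. As $\phi(p)^{-1}\Sigma\subset Ge$, we get $\ell\varrho(b)+\Imm\kappa(b)=\Lambda_0(\ell'b)$. Comparing $b$ with $ib$ shows that $\Imm\kappa(b)$ and $\Lambda_0(\ell'b)$ lie in $\im\ell$ for all $b$. This identifies the image.

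If $\Phi_p(w)\in\Omega$, the Kobayashi distances from $o$ to $x_{p,\epsilon}(w)$ and to $a_\epsilon o$ differ by $O(1)$, so $\lambda_p(w)>0$. Conversely, if $\lambda_p(w)>0$, then $\Omega$ contains a Euclidean ball of radius $\gtrsim\epsilon$ about $\phi(p)^{-1}x_{p,\epsilon}(w)$. So the $z$-coordinate of $\Phi_{p,\epsilon}(w)$ can move in a ball of fixed radius without leaving $\Omega$. By (S1), $\Phi_p(w)\in\Omega$.
\end{proof}

The space $B_p$ is a homogeneous variety, being an orbit of translations. Call $p$ \emph{regular} if $\dim B_p=d$ and $B_p$ meets $\Omega$. Equivalently, $\ell$ and $\ell'$ are injective and $\im\ell$ meets $C$. This is an open condition, and it makes $\Phi_p$ a proper embedding. A change of chart replaces $B_p$ by a $G$-translate.

By (S2), $\im\ell$ consists of the $\mf g_{-2}$-components of $\phi^{-1}d\phi$ on $T_p\Sigma$. On $T_p\Sigma\cap iT_p\Sigma$ these components vanish, and the $\mf g_{-1}$-components form $\im\ell'$. Near a regular point we may multiply $\phi$ by elements fixing $Y$ and $e$, and choose coordinates $s_1,s_2,\dots$ on $\Sigma$, so that
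\begin{equation}\label{eq:normal}
\phi^{-1}\partial\phi/\partial s_1\in Y_-+\mf g_{\ge-1}.
\end{equation}
A chart is \emph{regular} if \eqref{eq:normal} holds and all its points on $\Sigma$ are regular. Then $o\in B_p$.

In a regular chart, the Lie algebra generated by $\mf s$, $\im\ell$ and $\im\ell'$ is stable under $\ad\xi$, by (S3). So it is reductive, and its non-compact part defines a Hermitian subgroup $L_p$ with the same orbit through $o$. By (S2) and Lemma \ref{lem:cone},
\begin{equation}\label{eq:BL}
B_p\subset L_p(\C)o,\qquad B_p\cap\Omega\subset\Omega_{L_p}.
\end{equation}

\subsection{Volume growth}
Fix a continuous compactly supported $\chi\colon\R^c\to[0,1]$ equal to $1$ near $0$. Fix also a continuous compactly supported $\beta(\Ree a,b)\ge0$ with integral $1$ and $\beta(0)>0$. For $x$ close to $\Sigma$, the equation $x=x_p(a,b)$ defines a local diffeomorphism $p\mapsto(\Ree a,b)$. Let $dp$ be the smooth density on $\Sigma$ given by its Jacobian at $p=x$. By a change of variables, $\eta^{-d}\int\beta(x_{p,\eta}^{-1}(x))\,dp\to1$ as $\eta\to0$ and $x\to\Sigma$. Hence, for any measures $\nu_\eta$, and any functions $F_\eta\ge0$ supported where $v=O(\eta)$ in a fixed compact part of the chart,
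\begin{equation}\label{eq:unfold}
\int F_\eta\,d\nu_\eta=(1+o(1))\int_\Sigma\Big(\eta^{-d}\int_{\C^d}\beta\;x_{p,\eta}^*(F_\eta\,d\nu_\eta)\Big)dp.
\end{equation}
The inner integrals are over a fixed bounded set.

Put $Z_\epsilon=\{x\in A:\|x\|\le1-\epsilon\}$. A \emph{regular cutoff} is a family of functions $\Psi_\epsilon=\sum_j\psi_j\,\chi(v_j/R\epsilon)$. Here $R>0$, and the finitely many continuous functions $0\le\psi_j\le1$ have disjoint compact supports in regular charts.

\begin{prop}\label{prop:volume}
We have $\vol(Z_\epsilon)\asymp\epsilon^{-d}$. For every $\delta>0$ there is a regular cutoff, supported away from any given proper subvariety of $A$, such that
\[\limsup_{\epsilon\to0}\,\epsilon^d\int_{Z_\epsilon}(1-\Psi_\epsilon)\,\omega^d<\delta.\]
\end{prop}
\begin{proof}
We use the Chern--Levine--Nirenberg inequalities and Bedford--Taylor theory \cite[Chapter III, \S3]{Dem}. Let $f_\epsilon(t)=-\epsilon\log(1-t)$ for $t\le1-\epsilon$, continued linearly with slope $1$, and let $f_0(t)=\max(t-1,0)$. The functions $\rho_\epsilon=\operatorname{tr}f_\epsilon(P^*P)$ are convex on $\C^N$ and converge uniformly to $\rho_0$. So the measures $m_\epsilon=(dd^c\rho_\epsilon)^d$ on $A$ converge weakly to $m_0$, which gives no mass to $\Omega$ or to proper subvarieties. By \eqref{eq:metric},
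\begin{equation}\label{eq:dominate}
\epsilon^d\omega^d\lesssim m_\epsilon\quad\text{on }Z_\epsilon.
\end{equation}
This gives the upper bound for the volume.

The convex function $u=\epsilon^{-1}f_\epsilon(\|x\|)$ has uniformly bounded oscillation on unit balls. Applying Chern--Levine--Nirenberg on these balls gives $\int_{Z_{\epsilon/2}}(dd^cu)^d\lesssim\vol(Z_{c_0\epsilon})$ for a constant $c_0>0$. Choose $r_0<1$ with $A\cap r_0\Omega\ne\emptyset$. Let $u_1=\max(\|x\|,r_0+c_1|x|^2)$, where $|\cdot|$ is the Euclidean norm and $c_1>0$ is small. For small $\epsilon$, the function $\epsilon u-u_1$ is constant on $1-\epsilon\le\|x\|\le1$. By Stokes' theorem the last integral equals $\epsilon^{-d}\int_{Z_{\epsilon/2}}(dd^cu_1)^d$. As $u_1$ is strictly plurisubharmonic on $r_0\Omega$, the lower bound follows.

Now work in a chart, and let $\eta\to0$ and $\epsilon/\eta\to0$. Then $\eta^{-1}(f_\epsilon(1+\eta t)-f_\epsilon(1))\to\max(t,0)$ locally uniformly. The eigenvalues of $P^*P$ away from $1$ contribute $O(\epsilon)$ to $\rho_\epsilon$. So, up to additive constants, $\eta^{-1}\rho_\epsilon\circ x_{p,\eta}$ converges locally uniformly, to a limit independent of how $\eta$ and $\epsilon/\eta$ tend to $0$. Let $\psi\ge0$ be continuous with compact support in the chart. By \eqref{eq:unfold}, the integral $\int\psi\chi(v/\eta)\,dm_\epsilon$ has a limit with the same independence. Taking $\epsilon=0$ identifies this limit as $\int_\Sigma\psi\,dm_0$. Consequently
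\begin{equation}\label{eq:noescape}
\lim_{R\to\infty}\limsup_{\epsilon\to0}\int\psi\,(1-\chi(v/R\epsilon))\,dm_\epsilon=\int_{A\smallsetminus\Sigma}\psi\,dm_0.
\end{equation}

Choose disjoint compact sets $K_j$ that carry all but $\delta$ of $m_0(A\cap\partial\Omega)$ and avoid the given subvariety. We take each inside one generic stratum, and either inside a regular chart or inside the non-regular part of a chart. Take $\psi_j$ equal to $1$ near $K_j$, with supports so small that the right sides of \eqref{eq:noescape} have sum less than $\delta$. By \eqref{eq:dominate}, for large $R$ the function $1-\sum\psi_j\chi(v_j/R\epsilon)$ has integral $O(\delta\epsilon^{-d})$ over $Z_\epsilon$ as $\epsilon\to0$. This remains true, with the same $R$, if the $\psi_j$ are decreased while staying equal to $1$ near $K_j$.

It remains to discard the non-regular $K_j$. Apply \eqref{eq:unfold} to $\epsilon^d\int_{Z_\epsilon}\psi_j\chi(v_j/R\epsilon)\omega^d$, with $\eta=\epsilon$. The inner integrals are integrals of $\Phi_{p,\epsilon}^*\omega^d$. By Lemma \ref{lem:cone} they are bounded, and tend to $0$ if $p$ is not regular. Shrinking the support of $\psi_j$ towards $K_j$ therefore makes this term as small as we wish.
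\end{proof}

\begin{cor}\label{cor:essential}
Essential tuples exist. A tuple $k$ is essential if and only if $\omega^k|_{B_p\cap\Omega}\not\equiv0$ for some regular $p$, and this is an open condition on $p$.
\end{cor}
\begin{proof}
The form $\omega^d$ is a positive combination of the $\omega^k$, which gives the first claim. It also lets us test essentiality after inserting a regular cutoff. Then apply \eqref{eq:unfold} to the measures $\epsilon^d\omega^k|_{Z_\epsilon}$.
\end{proof}

\begin{cor}\label{cor:count}
Let $\dim V=N$ and let $Q\subset S$ be compact. There are $O(\epsilon^{-d})$ isolated points $(x,s)$ of $V\cap E_q$ in $Z_\epsilon\times Q$. For every $\delta>0$ there is a regular cutoff $\Psi'_\epsilon$, supported away from any given proper subvariety of $A$, such that for small $\epsilon$ all but $\delta\epsilon^{-d}$ of them have $\Psi'_\epsilon(x)=1$.
\end{cor}
\begin{proof}
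For such a point, let $Z(x)$ be the connected component through $x$ of the intersection of $A$ with the unit ball about $x$. These sets lie in $Z_{c_0\epsilon}$ for a constant $c_0>0$. They have volume $\gtrsim1$ by Lelong's inequality, and bounded overlap by Lemma \ref{lem:finite}. This proves the first claim. It also shows, with $\Psi$ as in Proposition \ref{prop:volume}, that only $O(\delta\epsilon^{-d})$ of them miss the support of $\Psi_{c_0\epsilon}$.

Each of the others contains a point $x_{p,\epsilon}(w)$ with $p$ close to some $\supp\psi_j$ and $w$ bounded. By Lemma \ref{lem:cone}, $a_\epsilon^{-1}\phi(p)^{-1}Z(x)$ lies in a fixed compact subset of $\Omega$. As $\Phi_p$ is proper, $\Phi_{p,\epsilon}$ maps a fixed large sphere outside this compact set. Being connected, $Z(x)$ lies in the image under $x_{p,\epsilon}$ of the ball that the sphere bounds. So it suffices to increase $R$ and slightly enlarge the $\psi_j$.
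\end{proof}

\subsection{Limit distribution modulo $\Gamma$}
Fix a $\Gamma$-stable lattice $\mf g_{\mathbb Z}\subset\mf g_\Q$. We recall the standard results on translates of curves. Part (i) below follows from \cite[Proposition 3.4 and Theorem 5.2]{KM}. Part (ii) is Ratner's theorem \cite{RatA} together with the linearization of \cite{DM}; for analytic curves see \cite[\S4]{Sh09} and \cite{RZ}.

\begin{thm}\label{thm:linear}
Let $\phi\colon[0,1]\to G$ be analytic, let $b_j\in G$, and let $\mu_j$ be the image of Lebesgue measure under $s\mapsto\Gamma\phi(s)b_j$.
\begin{enumerate}[(i)]
\item If $\sup_s|(\phi(s)b_j)^{-1}w|$ has a positive lower bound independent of $j$ and of $0\ne w\in\bigwedge\mf g_{\mathbb Z}$, then the $\mu_j$ are tight.
\item Suppose that $\mu_j$ tends to a probability measure invariant under $\exp(\R Y_-)$. Its ergodic components are the invariant measures of closed orbits $\Gamma\bs\Gamma Hg$ with $H$ rational. Let $H$ have least dimension among the groups that occur with positive probability, and let $w_H$ span $\bigwedge^{\dim H}\mf h_\Q$. There are $\gamma_j\in\Gamma$ and a compact set $D\subset\{w:Y_-\wedge w=0\}$ such that $\sup_s\operatorname{dist}((\phi(s)b_j)^{-1}\gamma_jw_H,D)\to0$.
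\end{enumerate}
\end{thm}

\begin{prop}\label{prop:curve}
Let $\phi\colon[0,1]\to G$ be analytic, with $\phi^{-1}\phi'\in Y_-+\mf g_{\ge-1}$. There is a rational $H$, and for almost all $s$ there is $g_s\in G$, with the following properties.
\begin{enumerate}[(i)]
\item $\phi(s)a_\epsilon\in Hg_{s,\epsilon}$ with $g_{s,\epsilon}\to g_s$, and $\Ad(g_s)\mf s\subset\mf h$.
\item The image of $ds$ under $s\mapsto(s,\Gamma\phi(s)a_\epsilon)$ converges to $\int\delta_s\otimes\mu_s\,ds$, where $\mu_s$ is the invariant probability measure of $\Gamma\bs\Gamma Hg_s$.
\item If $\lim\phi(s)a_\epsilon o$ lies in the closure of no proper special subvariety of $\Omega$, then $Hg_so$ contains a Hodge generic point.
\end{enumerate}
\end{prop}
\begin{proof}
For $0\neq w\in\bigwedge\mf g$, decompose $w(s)=\phi(s)^{-1}w$ into $Y$-weight components $w_j(s)$. Let $j$ be least with $w_j\not\equiv0$. The equation $w'=-(\phi^{-1}\phi')w$ gives $Y_-w_j=0$. Hence $j\le0$, and if $j=0$ then $w_0(s)$ is $\mf s$-invariant. It follows that $\sup_s|a_\epsilon^{-1}w(s)|\gtrsim|w|$, uniformly in $w$ and $\epsilon\le1$. So the measures in (ii) are tight. Their limits are invariant under $\exp(\R Y_-)$, because $a_\epsilon^{-1}\phi(s)^{-1}\phi(s+\epsilon t)a_\epsilon\to\exp(tY_-)$.

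Take a convergent subsequence and apply Theorem \ref{thm:linear}(ii). The vectors $\gamma_jw_H$ are bounded, so we may assume them constant, and equal to $w=w_H$ after conjugating $H$. Then $w(s)$ has no negative weights, $Y_-\wedge w_0(s)=0$, and $w_0(s)\ne0$ for all but finitely many $s$. For these $s$, the algebras $\mf h_t=\Ad(\phi(s)\exp(tY))^{-1}\mf h$ converge at rate $O(e^{-t})$. Their limit contains $Y_-$ and is normalized by $\mf s$, so it contains $\mf s$.

Let $Y_t$ be the orthogonal projection of $Y$ to $\mf h_t$, so that $Y-Y_t=O(e^{-t})$. Define $h_t\in H$ by $h_0=1$ and $\dot h_th_t^{-1}=\Ad(\phi(s)\exp(tY))Y_t$. The curve $h_t^{-1}\phi(s)\exp(tY)$ has left logarithmic derivative $Y-Y_t$, so it converges, locally uniformly in $s$. This proves (i).

By (i), the fiber over $s$ of any limit measure is supported on $\Gamma\bs\Gamma Hg_s$. For our subsequence, the minimality of $\dim H$ forces almost every ergodic component of this fiber to be $\mu_s$. If another subsequence gave other orbits, (i) would give inclusions in both directions. This proves (ii).

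If $Hg_so$ has no Hodge generic point, it lies in a single proper special subvariety, by Baire's theorem and analyticity. By (i), the distance from $\phi(s)a_\epsilon o$ to this subvariety tends to $0$. This proves (iii).
\end{proof}

\begin{cor}\label{cor:equi}
In a regular chart, the image of $dp$ under $p\mapsto(p,\Gamma\phi(p)a_\epsilon)$ converges to $\int\delta_p\otimes\mu_p\,dp$. For almost all $p$, the measure $\mu_p$ is the invariant probability measure of an orbit $\Gamma\bs\Gamma H_pg_p$ as in Proposition \ref{prop:curve}, and $g_pL_pg_p^{-1}\subset H_p$.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:curve} to the curves in the direction $s_1$. Flowing for time $\epsilon t$ along an arbitrary vector field on $\Sigma$ shows that almost every $\mu_p$ is invariant under $\exp(\im\ell)$. Flowing for time $\sqrt\epsilon t$ along a field in $T\Sigma\cap iT\Sigma$ gives invariance under $\exp(\im\ell')$. With (i), this gives the inclusion.
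\end{proof}

\section{Totally Geodesic Subvarieties}\label{sec:geodesic}

\subsection{Free subvarieties need not be dense}
Freeness does not force $H_p=G$.

\begin{exmp}\label{ex:tube}
Let $S_1$ be a Hilbert modular fourfold whose field has a quadratic subfield. The subfield gives a rational subgroup $H$ acting on $\mathbb H^4$ by quadruples $(g,g,g',g')$. The totally geodesic curve $Z=\{(z,z,y_3,y_4):z\in\mathbb H\}$ lies in one $H$-orbit. So $q(Z)$ lies in a closed set of real dimension at most $5$.

The hypersurface $z_1=z_2$ is not special, because the Galois group permutes the four factors transitively. Hence $Z$ is Hodge generic for very general $(y_3,y_4)$, and then $q(Z)$ is Zariski dense by Theorem \ref{thm:AS}. Thus $Z\times S_1$ is broad and free. This shows that the Euclidean density in \cite[Theorem 1.2]{EZ} needs the hypothesis used in its proof, namely that the group defining $Z$ lies in no proper $\Q$-subgroup.
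\end{exmp}

\begin{exmp}\label{ex:counter}
Keep $Z$ and $S_1$, and let $S_2=\Gamma_2\bs\Omega_2$ be a four-dimensional ball quotient. Take a finite morphism $\theta$ from the Baily--Borel compactification of $S_1$ to $\mathbb P^4$. The closure of $\theta(q(Z))$ has measure zero, so after a projective transformation it misses $\Omega_2\subset\C^4$. The conditions $x_1\in Z^{\rm Zar}$ and $x_2=\theta(s_1)$ define a broad and free variety in $\C^8\times S_1\times S_2$ that is disjoint from $E_q$. So broadness of $A\times W$ cannot be weakened to broadness of $V$ in Corollary \ref{cor:geodesic}.
\end{exmp}

\subsection{Conservation of the number of zeros}
Let $L$ be Hermitian and $m=\dim\Omega_L$. Let $F=(F_1,\dots,F_m)$ and $\sigma$ be holomorphic sections of one power of the canonical bundle of $S$, with bounded Petersson norms. Let $y\colon\D\to\Omega_{L^\perp}$ be a holomorphic map from a connected Riemann surface. For $\Gamma g\in\Gamma\bs G$, pull $F$ and $\sigma$ back by
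\[\Omega_L\times\D\to S,\qquad(lo,\zeta)\mapsto q(gl\,y(\zeta)).\]
Call $(\Gamma g,\zeta)$ \emph{barren} if, on $\Omega_L\times\{\zeta\}$, $F$ has no simple zero at which $\sigma\ne0$.

\begin{prop}\label{prop:conservation}
Let $\mu$ be an $L$-invariant probability measure on $\Gamma\bs G$. If $\supp\mu\times\gamma$ consists of barren points for some real analytic arc $\gamma\subset\D$, then so does $\supp\mu\times\D$.
\end{prop}
\begin{proof}
We show that the mean number of zeros is essentially independent of $\zeta$, using cutoffs like those in the Skoda--El Mir theorem \cite[Chapter III, \S2]{Dem}. Estimates are locally uniform on $\D$.

\emph{Averaging.} Consider families $\alpha=(\alpha^g)$ of forms on $\Omega_L\times\D$ with $\alpha^{gl}=l^*\alpha^g$, whose derivatives are locally bounded uniformly in $g$. Cauchy's estimates provide such bounds for the smooth forms below. The average $\int\alpha^g\,d\mu$ is $L$-invariant, so it is a sum of products of invariant forms on $\Omega_L$ with forms on $\D$. Let $[\alpha]$ be the coefficient of the volume form of $\Omega_L$. Invariant forms on a symmetric space are closed. Hence $\alpha\mapsto[\alpha]$ commutes with $d$ and $d^c$. It also preserves positivity.

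The Wronskian $\tau=\sigma^{m+1}d(F_1/\sigma)\wedge\dots\wedge d(F_m/\sigma)$, with differentials taken along $\Omega_L$, is a holomorphic section of a metrized line bundle. It satisfies $|\tau|\lesssim|\sigma|+|F|\lesssim1$. The zeros we wish to exclude are the zeros of $F$ with $\tau\ne0$. Let $D(\zeta)$ be their mean number, with respect to $\mu$, per unit volume of $\Omega_L\times\{\zeta\}$. For large $T$, write $D=D_T^++D_T^-$, according to whether $|\tau|>2e^{-T}$ or not.

\emph{Smoothing the count.} Put $\delta=e^{-10T}$. Let $\Theta$ be the pullback under $F/(\delta\sigma)$ of a fixed smooth probability form supported in the unit ball of $\C^m$. Let $\chi_T=\chi_0(T^{-1}\log|\tau|)$, where $\chi_0$ increases smoothly from $0$ on $(-\infty,-2]$ to $1$ on $[-1,\infty)$. The smooth function $n_T=[\chi_T\Theta]$ on $\D$ is an average, over $|t|\le\delta$, of the mean number of solutions of $F=t\sigma$ weighted by $\chi_T$.

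At such a solution with $|\tau|\ge e^{-3T}$, the derivative of $F-t\sigma$ along $\Omega_L$ has inverse $O(e^{3T})$. These solutions are thus $\gtrsim e^{-3T}$ apart. By the inverse function theorem, each moves by $O(e^{-7T})$ as $t$ varies in $|t|\le\delta$, and $|\tau|$ changes by a factor less than $2$. Therefore
\begin{equation}\label{eq:compare}
\tfrac12D_T^+\le n_T\le2D,\qquad[\mathbf 1_{\{e^{-2T}\le|\tau|\le e^{-T}\}}\Theta]\le2D_T^-.
\end{equation}

\emph{An energy bound.} Fix a closed semipositive $L$-invariant $(1,1)$-form $\varpi$, independent of $g$, that dominates the curvatures of the two line bundles. Put $u=\log(|F|^2+\delta^2|\sigma|^2+\delta^4)$ and $\varpi_u=\varpi+dd^cu$. Then $u=O(T)$ and $\varpi_u\ge0$. Where $|\sigma|\ge\delta$ we have $\varpi_u\ge\frac12dd^c\log(|F/\sigma|^2+\delta^2)$. On the support of $\chi_T\Theta$ we have $|\sigma|\gtrsim e^{-2T}$, so $\Theta\lesssim\varpi_u^m$ there. Moreover
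\[[\varpi^{m-j}\varpi_u^j]=[\varpi^m],\qquad[\varpi\,\varpi_u^m]=[\varpi^{m+1}]+dd^c\sum_{j<m}[u\,\varpi^{m-j}\varpi_u^j].\]
The first identity gives $n_T=O(1)$. So $D$ is bounded and $D_T^-\to0$ pointwise. For a test function $b\ge0$ on $\D$, the two identities and integration by parts give $\int b\,[\varpi\,\varpi_u^m]=O(T)$.

Let $\vartheta$ vanish on $(-\infty,-2]$ and satisfy $\vartheta''=(\chi_0')^2$. The functions $\vartheta_T=\vartheta(T^{-1}\log|\tau|)$ are uniformly bounded, and $d\chi_T\wedge d^c\chi_T\le dd^c\vartheta_T+c_0T^{-1}\varpi$ for a constant $c_0$. Hence
\[\int b\,[d\chi_T\wedge d^c\chi_T\wedge\Theta]\lesssim\int[\vartheta_T\varpi_u^m]\,dd^cb+\frac{c_0}T\int b\,[\varpi\,\varpi_u^m]=O(1).\]

\emph{Conclusion.} We have $dn_T=[d\chi_T\wedge\Theta]$. By Cauchy--Schwarz, the last bound and \eqref{eq:compare},
\[\int b\,|dn_T|\lesssim\Big(\int b\,D_T^-\Big)^{1/2}\longrightarrow0.\]
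On $\gamma$ we have $D=0$, so $n_T=0$. Integrating along segments transverse to $\gamma$ gives $n_T\to0$ in $L^1$ on an open set. By the Poincar\'e inequality and connectedness, $n_T\to0$ in $L^1_{\rm loc}(\D)$. So $D=0$ almost everywhere, by \eqref{eq:compare}. Since non-barren points form an open set, none lies in $\supp\mu\times\D$.
\end{proof}

\subsection{Intersections with totally geodesic subvarieties}

\begin{lem}\label{lem:lie}
Let $M$ be Hermitian and $H'\supset M$ a closed connected subgroup of $G$. If the centralizer $\mf z$ of $\mf m$ in $\mf h'$ lies in $\mf k$, then $H'o$ is a complex submanifold.
\end{lem}
\begin{proof}
As $\mf h'=\mf z\oplus[\mf m,\mf h']$, the tangent space $E\subset\mf p$ of $H'o$ lies in $[\mf m,\mf g]$. It is stable under the element $\xi_M\in\mf m\cap\mf k$ that defines the complex structure of $\Omega_L$ for $L=M$. Write $\mf p_\C=\mf p^+\oplus\mf p^-$. The element $-i\xi_M$ is a positive combination of the brackets $[X_j,X_j^*]$, where $X_j$ runs over orthonormal bases of the $\mf p^+$-parts of the simple factors of $\mf m$. Since $\mf p^+$ is abelian, for $w\in\mf p^+$ we have $\langle[[X_j,X_j^*],w],w\rangle=|[X_j^*,w]|^2$. These all vanish only if $w$ centralizes $\mf m$. So on $[\mf m,\mf g]_\C$, the operator $-i\ad\xi_M$ is positive definite on the $\mf p^+$-part and negative definite on the $\mf p^-$-part. Hence $E_\C$ is the sum of its intersections with $\mf p^+$ and $\mf p^-$.
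\end{proof}

\begin{thm}\label{thm:geodesic}
Let $L$ be Hermitian, with non-trivial projection to every factor $\mathbf G_i$, and let $go$ be Hodge generic. Let $W\subset S$ be irreducible and Hodge generic, with $L(\C)o\times W$ broad. Then $q(g\Omega_L)\cap W$ is Zariski dense in $W$.
\end{thm}
\begin{proof}
Fix a dense Zariski open $W'\subset W$ and put $m=\dim\Omega_L$. If $\dim W>N-m$, replace $W$ by a component of a very general hyperplane section. This changes $\dim W_I$ to $\min(\dim W_I,\dim W-1)$. Broadness is kept, because $\dim(\Omega_L)_I\ge m-N_{I^c}$. So assume $\dim W=N-m$. After shrinking $W'\subset W^\circ$, we have $W'=\{F=0,\ \sigma\ne0\}$, cut out transversally by $F=(F_1,\dots,F_m)$. Here $F_i$ and $\sigma$ are sections of a high power of the Baily--Borel bundle vanishing on the boundary, so their Petersson norms are bounded.

Let $\mathcal X\subset\Gamma\bs G$ be the set of $\Gamma g$ for which $g\Omega_L$ has no transverse intersection point with $q^{-1}(W')$. It is closed and $L$-invariant, and $\mathcal X\ne\Gamma\bs G$ by Lemma \ref{lem:broad}. Suppose that the given $\Gamma g$ lies in $\mathcal X$. Consider all pairs $(M,g)$ in which $M$ is Hermitian and contains $L$ as a normal subgroup, $go$ is Hodge generic, and $\Gamma gM\subset\mathcal X$. Choose one with $\dim M$ maximal. Let $\Gamma Hg\subset\mathcal X$ be the closure of $\Gamma gM$, and let $Z$ be the connected centralizer of $M$ in $g^{-1}Hg$.

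If $Z$ fixes $o$, then Lemmas \ref{lem:lie} and \ref{lem:complex} give $H=G$, a contradiction. So $Zo\subset\Omega_{M^\perp}$ contains a semi-algebraic analytic arc through $o$. Its Zariski closure is a complex curve $A'$. In the normalization $y$ of $A'$, let $\D$ be the connected component of $y^{-1}(\Omega)$ that contains the arc. The points of $\Gamma\bs\Gamma Hg$ are barren along the arc, because $\Gamma HgZ\subset\mathcal X$. By Proposition \ref{prop:conservation} they are barren on all of $\D$. In particular,
\begin{equation}\label{eq:spread}
\Gamma gMc\subset\mathcal X\quad\text{for all }c\in M^\perp\text{ with }co\in y(\D).
\end{equation}

The curve $A'$ is unbounded, so the semi-algebraic domain $\D$ has an analytic boundary arc. Shrink it into a generic stratum of $A'\cap\partial\Omega_{M^\perp}$. Choose a coordinate in which it is real, with $\D$ above it. The function $1-\|y\|$ is positive and superharmonic on $\D$, so Hopf's lemma gives $1-\|y(s+i\epsilon)\|\gtrsim\epsilon$. By Lemma \ref{lem:cone} for the group $M^\perp$, the arc is regular and $\ell(1)\in C$. We obtain $\mf s\subset\operatorname{Lie}M^\perp$ and a curve $\phi$ in $M^\perp$ satisfying \eqref{eq:normal}, such that
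\[y(s+i\epsilon)=\phi(s)a_\epsilon c_{s,\epsilon}o,\qquad c_{s,\epsilon}\in M^\perp,\quad c_{s,\epsilon}\to1.\]

Apply Proposition \ref{prop:curve} to $g\phi$, obtaining $H''$ and $g_s$. As $M$ commutes with $M^\perp$, \eqref{eq:spread} gives $\Gamma H''g_sM\subset\mathcal X$ for almost all $s$. The curve $gA'$ contains the Hodge generic point $go$. So only countably many of its points lie in the Zariski closure of a proper special subvariety. By Proposition \ref{prop:curve}(iii), we can choose such an $s$ and $g''\in H''g_s$ with $g''o$ Hodge generic. The Hermitian group $M''$ with Lie algebra $\mf m\oplus\mf s$ satisfies $\Gamma g''M''\subset\mathcal X$. This contradicts the maximality of $M$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{The limiting equations}
Let $V$ be irreducible and free. Fix a countable algebraically closed field $\Bbbk\subset\C$ of definition for $S$, $V$ and the countably many families of weakly special subvarieties. If $p\in A$ is generic over $\Bbbk$, every component $W$ of $V_p$ is Hodge generic. All these components, for all such $p$, are conjugate under $\operatorname{Aut}(\C/\Bbbk)$. So the same special subvarieties serve for all of them in Lemma \ref{lem:typical}. Hence there is a smooth dense open $V^\circ\subset V$, defined over $\Bbbk$ and smooth over the smooth locus of $A$, such that $V^\circ_p\cap W\subset W^\circ$ for all these $p$ and $W$.

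Work in a regular chart. Let $I_0$ be the set of $i$ with $p_i\in\partial\Omega_i$, and let $J_0$ be its complement. Call $p\in\Sigma$ \emph{good} if:
\begin{itemize}
\item the conclusions of Corollary \ref{cor:equi} hold at $p$, and $\{p\}\times\supp\mu_p$ lies in the support of the limit measure;
\item $H_pg_po$ contains a Hodge generic point, and $(H_pg_po)_{J_0}=\{p_{J_0}\}$;
\item $(p,q(p_{J_0}))$ is generic in $A\times S_{J_0}$ over $\Bbbk$.
\end{itemize}
Almost every $p$ is good. The second condition follows from freeness, from Proposition \ref{prop:curve}, and from the triviality of $a_\epsilon$ in the factors $J_0$. For the third, Theorem \ref{thm:AS} shows that the graph of $q$ over any open piece of $A\cap\Omega$ is Zariski dense in $A\times S$. So each proper subvariety of $A\times S_{J_0}$ pulls back to a proper analytic subset of the chart.

\begin{prop}\label{prop:limit}
Let $p$ be good.
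\begin{enumerate}[(i)]
\item If $B_p\times W$ is broad, then $q(H_pg_po)$ meets $V'_p$ for every dense Zariski open $V'\subset V^\circ$ defined over $\Bbbk$.
\item If $B_p\times W$ is not broad and $\dim V=N$, then $hg_pB_p\cap q^{-1}(V_p^\circ)=\emptyset$ for almost all $h\in H_p$.
\end{enumerate}
\end{prop}
\begin{proof}
We drop the subscript $p$ from $B,H,g,L$.

(i) As $B_{J_0}$ is a point, broadness gives $\dim W_{J_0}=N_{J_0}$. So $V\to A\times S_{J_0}$ is dominant. Let $W'\subset S_{I_0}$ be a component of its fiber over the generic point $(p,q(p_{J_0}))$. Then $W'$ is Hodge generic, a dense open part of it lies in $V'$, and $\dim W'_I=\dim W_{I\cup J_0}-N_{J_0}$ for $I\subset I_0$. By \eqref{eq:BL}, $L(\C)o\times W'$ is broad for $S_{I_0}$. The group $L$ projects non-trivially to each factor in $I_0$, because $\mf s$ does. Choose $h\in H$ with $hgo$ Hodge generic, and apply Theorem \ref{thm:geodesic} in $S_{I_0}$ to $hg\Omega_L\subset Hgo$.

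(ii) The homogeneous variety $O=\mathbf H(\C)go$ contains $gB$. Let $U$ be one of the countably many components of $O\cap q^{-1}(W^\circ)$, and take $J$ as in Lemma \ref{lem:typical}. We claim that $hgB\cap U$ is countable for almost all $h\in H$. Granting this, $hgB\cap q^{-1}(W^\circ)$ is discrete for almost all $h$, and so it is empty by Lemma \ref{lem:broad}.

If $\dim O_J+\dim W_J\ge N_J$, then $\dim U\le\dim O-d$. By Kleiman's dimension count, the claim holds for $h$ outside countably many analytic submanifolds of $\mathbf H(\C)$ of positive codimension. These meet $H$ in a null set. If $\dim B_J<\dim O_J$, then almost no $(hgB)_J$ contains the point $U_J$, and again the claim holds.

One of these two cases always occurs. Indeed, suppose $\dim B_J=\dim O_J$. By \eqref{eq:BL}, $(Hgo)_J$ is open in $O_J$, hence complex. By Lemma \ref{lem:complex} it equals $\Omega_{J\cap I_0}\times\{p_{J\cap J_0}\}$. Since $U\ne\emptyset$, we have $q(p_{J\cap J_0})\in W_{J\cap J_0}$. As $p$ is good, this forces $\dim W_{J\cap J_0}=N_{J\cap J_0}$. Therefore $\dim O_J+\dim W_J\ge N_J$.
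\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
In a regular chart, consider the following condition on $w\in\C^d$, with parameters $(\epsilon,p,\Gamma g)$:
\begin{equation}\label{eq:system}
(x,s):=\big(x_{p,\epsilon}(w),\,q(g\Phi_{p,\epsilon}(w))\big)\in V^\circ.
\end{equation}
For $g=\phi(p)a_\epsilon$ it says that $(x,q(x))\in V^\circ$. Locally it is a system of $N-\dim W$ holomorphic equations. The system extends continuously to $\epsilon=0$, where it reads $q(g\Phi_p(w))\in V_p^\circ$. By Corollary \ref{cor:essential} and Lemma \ref{lem:broad}, $V$ is broad at infinity if and only if $B_p\times W$ is broad for some regular $p$. In that case this holds on an open subset of a stratum.

\begin{proof}[Proof of (a)]
Let $V'\subset V^\circ$ be dense and Zariski open, and enlarge $\Bbbk$ so that $V'$ is defined over it. Choose a good $p$ with $B_p\times W$ broad, and any $w$ with $\Phi_p(w)\in\Omega$. By \eqref{eq:BL}, the point $g_p\Phi_p(w)$ lies in $H_pg_po$. So Proposition \ref{prop:limit}(i) gives $g\in H_pg_p$ with $q(g\Phi_p(w))\in V'_p$. By Lemma \ref{lem:broad} the solution set has the expected dimension at $w$, so this solution persists. The pair $(p,\Gamma g)$ is a limit of pairs $(p_j,\Gamma\phi(p_j)a_{\epsilon_j})$ with $\epsilon_j\to0$. For large $j$, \eqref{eq:system} therefore yields a point of $V'\cap E_q$.
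\end{proof}

\begin{proof}[Proof of (b)]
We may assume $f\ge0$. Fix $\theta>0$ and a continuous function $\varkappa$ with $\mathbf 1_{[1+\theta,\infty)}\le\varkappa\le\mathbf 1_{(1,\infty)}$. We first show that
\begin{equation}\label{eq:smooth}
\epsilon^d\sum\mult(x,s)\,f(x,s)\,\varkappa\big((1-\|x\|)/\epsilon\big)
\end{equation}
converges. By Corollary \ref{cor:count} and Lemma \ref{lem:finite}, it is enough to do this after inserting one term $\psi\chi(v/R\epsilon)$ of a regular cutoff. By \eqref{eq:unfold}, the sum then becomes
\[(1+o(1))\int_\Sigma\mathcal N(\epsilon,p,\Gamma\phi(p)a_\epsilon)\,dp.\]
Here $\mathcal N(\epsilon,p,\Gamma g)$ counts the isolated solutions of \eqref{eq:system}, with multiplicity, and with weight
\[\beta(w)\,f(x,s)\,\psi(x)\,\chi(v(x)/R\epsilon)\,\varkappa\big((1-\|x\|)/\epsilon\big).\]

The weight extends continuously to $\epsilon=0$. On its support $w$ is bounded, and $\Phi_{p,\epsilon}(w)$ stays in a compact subset of $\Omega$ by Lemma \ref{lem:cone}. So $\mathcal N$ is bounded, by Lemma \ref{lem:finite}. By Rouch\'e's theorem, $\mathcal N$ is continuous at each $(0,p,\Gamma g)$ for which all solutions are isolated. For good $p$ this holds for $\mu_p$-almost all $\Gamma g$: use Lemma \ref{lem:broad} if $B_p\times W$ is broad, and Proposition \ref{prop:limit}(ii) if it is not. Corollary \ref{cor:equi} now shows that the integral converges to
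\begin{equation}\label{eq:final}
\int_\Sigma\int\mathcal N(0,p,\cdot)\,d\mu_p\,dp.
\end{equation}

Let $l$ be the limit of \eqref{eq:smooth}. By the choice of $\varkappa$, the lower and upper limits of the expression in (b) lie between $l$ and $(1+\theta)^dl$. Letting $\theta\to0$ shows that they agree. The limit is a positive linear functional of $f$, hence a Radon measure.
\end{proof}

\begin{proof}[Proof of (c)]
If $V$ is not broad at infinity, then \eqref{eq:final} always vanishes, by Proposition \ref{prop:limit}(ii). Otherwise, let $V'$ be as in the proof of (a). Take $w=(ia,0)$ there, with $\ell a$ a large multiple of $Y_-$. Then $\beta(w)>0$, and $\lambda_p(w)>1+\theta$ because $\lambda_p(ia,0)$ is homogeneous of degree one in $a$. For suitable $\psi$, $R$ and $f\in C_c(V')$, the continuous function $\mathcal N(0,p,\cdot)$ is then positive at a point of $\supp\mu_p$. By countable exhaustion, one choice works for a set of $p$ of positive measure. So \eqref{eq:final} is positive, and $\mu_V(V')>0$.
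\end{proof}

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem \ref{thm:algebraic}]
Let $k$ be essential. As $\omega^k$ does not vanish identically on $A\cap\Omega$, we have $k_{I^c}\le\dim A_{I^c}$, that is, $k_I\ge d-\dim A_{I^c}$. So \eqref{eq:cond} implies that $V$ is broad at infinity. Theorem \ref{thm:main} gives Zariski density. It also gives the lower bound, since multiplicities are bounded by Lemma \ref{lem:finite}. The upper bound is in Corollary \ref{cor:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geodesic}]
Lemma \ref{lem:broad} gives $k$ with $\omega^k|_{A\cap\Omega}\not\equiv0$ and $k_I+\dim W_I\ge N_I$ for all $I$. By homogeneity, $\omega^k$ is a constant multiple of $\omega^d$ on $A\cap\Omega$. So $k$ is essential by Proposition \ref{prop:volume}, and Theorem \ref{thm:main}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dominant}]
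Here $A=\C^N$. At a regular point $\dim B_p=N$, so the coordinate $y$ is absent, which means that $p\in\sigma(\Omega)$. By Proposition \ref{prop:volume} and invariance under the stabilizer of $o$, the normalized volume of $r\Omega$ converges to the invariant probability measure on $\sigma(\Omega)$. By \eqref{eq:BL} and Lemma \ref{lem:complex}, we have $H_p=G$.

Let $V^\circ$ be the preimage of a dense Zariski open subset of $\C^N$ over which $\pi$ is finite and \'etale. We may use regular cutoffs supported in this subset. For $\epsilon=0$, all solutions of \eqref{eq:system} are simple, so the proof of Theorem \ref{thm:main}(b) applies without freeness and without multiplicities. Since $\mu_p$ is Haar measure, for each $s\in V_p$ the set $g^{-1}q^{-1}(s)$ has mean density $1/\vol(S)$ in $\Omega$. Put $\pi_*f(x)=\sum_{s\in V_x}f(x,s)$. By \eqref{eq:unfold}, the quantity \eqref{eq:final} is then also the limit of
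\[\frac{\epsilon^N}{\vol(S)}\int_\Omega\pi_*f\cdot\psi\,\chi(v/R\epsilon)\,\varkappa\big((1-\|x\|)/\epsilon\big)\,\omega^N.\]
Removing the cutoffs by Proposition \ref{prop:volume} and Corollary \ref{cor:count}, and letting $\theta\to0$, we obtain
\[\sum_{\|x\|<r}f(x,s)=\frac1{\vol(S)}\int_{r\Omega}\pi_*f\;\omega^N+o(\vol(r\Omega)).\]
Outside a proper subvariety, $\pi_*f$ is bounded and continuous, and the formula follows. If $S$ is compact, take $f=1$ on $V\cap(\overline\Omega\times S)$.
\end{proof}

\end{document}
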